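\documentclass[12pt,a4paper,twoside,reqno]{amsart}

\usepackage{hyperref,url}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\title[Chiral solutions of the Hull-Strominger system]{Chiral solutions of the Hull-Strominger system on non-K\"ahler Borcea-Voisin threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\avg}{avg}
\def\dbar{\bar\partial}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
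We solve the Hull-Strominger system on the crepant resolution of the quotient of a non-K\"ahler torus bundle over a K3 surface by an involution, whenever the quotient of the K3 surface is rational and contains a $(-2)$-curve. The slope parameter is positive, the gauge bundle is stable, and $\nabla$ is a Hermite-Yang-Mills connection on the holomorphic tangent bundle. This answers, for these threefolds, a question of Becker, Tseng and Yau. We obtain solutions with Bismut holonomy $\operatorname{SU}(3)$ and a non-zero number of generations on infinitely many homotopy types of simply connected threefolds, none of them bimeromorphic to a K\"ahler manifold.
\end{abstract}

\maketitle

\section{Introduction}

Consider a compact complex threefold $X$ with a holomorphic volume form $\Omega$, a holomorphic vector bundle $V$ over $X$, and a constant $\alpha>0$. The Hull-Strominger system \cite{Hull,Strom} asks for hermitian metrics $\omega$ on $X$ and $h$ on $V$ such that
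\begin{equation}\label{eq:HS}
\begin{split}
F_h\wedge\omega^2&=0,\\
d(\|\Omega\|_\omega\,\omega^2)&=0,\\
dd^c\omega-\frac{\alpha}{4}(\tr R_\nabla\wedge R_\nabla-\tr F_h\wedge F_h)&=0,
\end{split}
\end{equation}
where $dd^c=2i\partial\dbar$. The last equation, the Bianchi identity, involves a connection $\nabla$ on the tangent bundle. We take $\nabla$ to be the Chern connection of a hermitian metric $h_0$ on the holomorphic tangent bundle $TX$, and we require
\begin{equation}\label{eq:HYM}
R_\nabla\wedge\omega^2=0.
\end{equation}
This choice is discussed in \cite{CPY1,GFGM}. It makes \eqref{eq:HS} imply the heterotic equations of motion \cite{Ivanov}.

Compact solutions have been obtained by perturbation on K\"ahler threefolds \cite{AGF,CPY2,LiYau}, by invariant methods on quotients of Lie groups \cite{FeiYau,FIUV}, and by reduction on fibrations over curves of high genus \cite{FHP} or over K3 surfaces. Among these, only the last construction gives simply connected manifolds without K\"ahler metrics. It is due to Fu and Yau \cite{FuYau}, who worked with the Chern connection of $\omega$ on the torus bundles of Goldstein and Prokushkin \cite{GoPro}, and it was extended to K3 orbifolds in \cite{FGM,FGV}. Garcia-Fernandez \cite{GF} found solutions satisfying \eqref{eq:HYM} on the Goldstein-Prokushkin threefolds and proved that T-duality exchanges them. His connection $\nabla$ induces a non-standard holomorphic structure on the tangent bundle. In all the examples over K3 surfaces the Euler characteristic vanishes, and so does the number of generations $\frac12|c_3(V)|$.

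To remedy this, Becker, Tseng and Yau \cite{BTY} divided the torus bundles by finite groups and observed that the crepant resolutions can have non-zero Euler characteristic. They left open whether the resolutions carry solutions of \eqref{eq:HS}, and whether one can have $c_3(V)\neq0$ \cite[Sections 2--4]{BTY}. Backgrounds of this kind are expected from string duality \cite{BeSe,DRS}, and the orbifolds have been studied on the worldsheet in \cite{IsPr}. Two steps towards the problem have been taken. Fu, Tseng and Yau \cite{FTY} constructed non-compact solutions on torus bundles over the Eguchi-Hanson space. Giusti and Spotti \cite{GiSp} proved a gluing theorem for the second equation in \eqref{eq:HS} at isolated singularities, without the Bianchi identity.

In this paper we answer both questions for a large class of involutions. Let $Z\to S$ be a Goldstein-Prokushkin threefold, with an involution $\iota$ which reflects the fibres and is non-symplectic on $S$. The resolution $X$ of $Z/\iota$ is a non-K\"ahler twist of a Borcea-Voisin threefold \cite{Borcea,Voisin}. In Theorem \ref{thm:main} we solve \eqref{eq:HS} and \eqref{eq:HYM} on $X$, with $V$ stable of rank three, assuming only that $\iota$ has fixed points and that $S/\iota$ contains a $(-2)$-curve. In Theorem \ref{thm:top} and Corollary \ref{cor:ex} we show that $X$ is simply connected and not bimeromorphic to a K\"ahler manifold, that the Bismut holonomy is $\operatorname{SU}(3)$, and that every value $\chi(X)=c_3(V)\in\{0,\pm12,\dots,\pm96\}$ occurs for infinitely many homotopy types. We know of no earlier solutions with these properties.

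The main difficulty is that the Bianchi identity forces the area of the fibres to be of order $\alpha$. Along the exceptional divisors the curvature is then at least of order $1/\alpha$, so the terms in $\alpha$ are not individually small. We deal with this by making them cancel. The bundle $V$ will be isomorphic to $TX$ except over the $(-2)$-curve, where it has one instanton less. A torus bundle over the Eguchi-Hanson space, as in \cite{FTY}, is placed there, and the missing instanton balances the twisting of $Z$. When the curve is small it has small capacity. We deduce that the Hermite-Einstein metrics of $V$ and $TX$ almost coincide near the exceptional divisors, for every metric $\omega$ near the approximate solution (Lemma \ref{lem:cancel}). A second difficulty is that the tangent bundle of $Z/\iota$ is not stable. It is the resolution that makes it stable, and Lemma \ref{lem:poincare} is the quantitative form of this fact.

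We vary $\omega$ by Bott-Chern secondary forms and forms $(d\xi)^{1,1}$, following Garcia-Fernandez, Rubio, Shahbazi and Tipler \cite{GRST}. With these variations the conformally balanced equation linearizes to the Laplacian on one-forms, up to torsion. All our estimates then follow from the maximum principle, although the fibres collapse.

\section{Approximate solutions on Becker-Tseng-Yau threefolds}\label{sec:approx}

Let $S$ be a K3 surface with holomorphic volume form $\Omega_S$, and let $\iota$ be an involution with fixed points such that $\iota^*\Omega_S=-\Omega_S$. The fixed locus is a smooth curve $D$, the quotient $B=S/\iota$ is a smooth rational surface, and the branch curve lies in $|-2K_B|$. We assume throughout that
\begin{equation}\label{eq:hyp}
B\text{ contains a smooth rational curve $\Gamma$ with }\Gamma^2=-2.
\end{equation}
Rational components of the branch curve have square $-4$, and $K_B\cdot\Gamma=0$. Hence $\Gamma$ misses the branch curve and lifts to two disjoint curves $\Gamma_\pm\subset S$. Contracting them gives a projective orbifold $S_0$ with two nodes. We fix an $\iota$-invariant Ricci-flat K\"ahler metric $\omega_S$ on $S_0$ (see \cite{Joyce}). It is real analytic, and it is not flat because the orbifold Euler number of $S_0$ is $21$. Its holonomy algebra on any open set is therefore $\mathfrak{su}(2)$.

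Let $E=\CC/\Pi$ be an elliptic curve, and choose
\begin{equation}\label{eq:kappa}
0\neq\kappa\in\Pic(S)\otimes\Pi\subset H^{1,1}(S),\qquad\iota^*\kappa=-\kappa.
\end{equation}
By the Hodge index theorem, $\|\kappa\|^2:=-\kappa\cdot\bar\kappa>0$. Let $p\colon Z\to S$ be the holomorphic principal $E$-bundle with class $\kappa$ \cite{GoPro}. Any closed anti-invariant $(1,1)$-form $\phi_*$ in $\kappa$ is the curvature $d\sigma_*$ of a connection form $\sigma_*$ of type $(1,0)$. As $S$ is simply connected, $\iota$ lifts to a biholomorphism of $Z$ with $\iota^*\sigma_*=-\sigma_*$. The lift reflects the fibres over $D$, so its square, a constant translation, is the identity. Its fixed locus $\tilde D$ is an unramified four-fold cover of $D$. We define
$$
X=(\operatorname{Bl}_{\tilde D}Z)/\iota,\qquad\pi\colon X\to B.
$$
This is a smooth threefold, and $\Omega_S\wedge\sigma_*$ induces a holomorphic volume form on it.

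Our metrics depend on a small parameter $\ell>0$, the size of the fibres. Put
$$
\delta=\tfrac1{100},\qquad\eps=\ell^{1+5\delta},\qquad\rho=\ell^{3/4},\qquad R=\ell^{1/2}.
$$
All statements below are for $\ell$ sufficiently small, and $c,C$ denote positive constants independent of $\ell$. We will insert Eguchi-Hanson metrics of size $\rho$ at $\Gamma$ and of size $\eps$ along $\tilde D$.

Let $u$ be the squared radius on $\CC^2/\pm1$. For $a>0$ set
$$
x_a=\sqrt{u^2+a^4},\qquad e_a=\frac{u}{x_a+a^2},\qquad\Psi_a=x_a+a^2\log e_a.
$$
The Eguchi-Hanson metric on $T^*\PP^1$ is $\omega^{EH}_a=\frac i2\partial\dbar\Psi_a$. For $u\geq a^2$ we have $\Psi_a-u=O(a^4/u)$ and $\log e_a=O(a^2/u)$, with the corresponding bounds on derivatives. For a function $f$ of $x_a$,
\begin{equation}\label{eq:radial}
\Lambda_{\omega_a^{EH}}\big(\tfrac i2\partial\dbar f\big)=x_a^{-1}\big((x_a^2-a^4)f'\big)'.
\end{equation}
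The function $e_a^2$ is the squared norm of the canonical section of $\mathcal O(\PP^1)$ for a smooth metric, whose curvature is primitive by \eqref{eq:radial}. We also fix a cut-off function $\chi$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[4,\infty)$, and write $\chi_a=\chi(u/a^2)$.

\subsection*{The construction near $\Gamma$}
At the node under $\Gamma_+$ choose orbifold coordinates $(w_1,w_2)$ with $\omega_S=\frac i2\partial\dbar(u+\psi)$, where $u=|w_1|^2+|w_2|^2$ and $\psi=O(u^2)$. Write $\kappa=\kappa_0-\pi im([\Gamma_+]-[\Gamma_-])$, with $m\in\CC$ and $\kappa_0$ pulled back from $S_0$. The harmonic representative $\phi_0$ of $\kappa_0$ is anti-invariant, hence primitive. Near the node $\phi_0=\dbar\partial f_0$ with $f_0=O(u)$. Define
\begin{gather*}
\omega_{S,\ell}=\omega_S+\tfrac i2\partial\dbar\big(\chi_R(\Psi_\rho-u-\psi)\big),\\
f_\ell=\chi_R(m\log e_\rho-f_0),\qquad\phi_\ell=\phi_0+\dbar\partial f_\ell,
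\end{gather*}
and extend these to $\Gamma_-$ by symmetry. The forms $\omega_{S,\ell}$ and $\phi_\ell$ are smooth on $S$, and $\phi_\ell$ represents $\kappa$. Fix one small value $\ell_*$ and take $\phi_*=\phi_{\ell_*}$. Then
$$
\sigma=\ell\big(\sigma_*+\partial(f_\ell-f_{\ell_*})\big)
$$
is smooth on $Z$, and $d\sigma=\ell\phi_\ell$. We put $\Omega=\Omega_S\wedge\sigma$, with $\Omega_S$ scaled so that $\Omega$ has norm one for $\omega_S+\frac i2\sigma\wedge\bar\sigma$.

Over a punctured neighbourhood of $\Gamma$ the $(1,0)$-form $dy:=\sigma-\ell\partial(f_0+f_\ell)$ is closed. This gives a holomorphic frame $(\partial_{w_1},\partial_{w_2},\partial_y)$ of $TX$, whose first two elements are defined up to a common sign. Near $\Gamma$ let $L$ be the square root of $\mathcal O(\Gamma)$, and let $n$ be the two-valued section of $L$ whose square is the canonical section. We define the gauge bundle by
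\begin{equation}\label{eq:V}
V=\begin{cases}TX&\text{on }X\setminus\pi^{-1}(\Gamma),\\ \pi^*(L\oplus L^{-1}\oplus\mathcal O)&\text{near }\pi^{-1}(\Gamma),\end{cases}
\end{equation}
identifying $(\partial_{w_1},\partial_{w_2},\partial_y)$ with $(n,n^{-1},1)$. Its isomorphism class does not depend on $\ell$, and $\Omega$ trivializes its determinant. We write $V_0=TX$ and $V_1=V$.

\subsection*{The construction near $D$}
Take local coordinates on $S$ with $\iota(z,w)=(z,-w)$, so that $(z,w^2)$ are coordinates on $B$. Sorting the power series of local potentials by parity in $w$ and in $\bar w$, we can write
$$
\omega_S=\tfrac i2\partial\dbar(G+Q|w|^2),\qquad\sigma=dy+\ell\,\partial(wf_1+\bar wf_2).
$$
Here $G,Q,f_1,f_2$ are real analytic functions on $B$, with $Q>0$, and $y$ is an odd holomorphic fibre coordinate vanishing on a given sheet of $\tilde D$. The potentials are unique up to holomorphic and antiholomorphic functions. It follows that
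$$
\varsigma=Q|w|^2,\qquad\eta=y+\ell wf_1,\qquad\tau_1=w\,\dbar f_1,\qquad\tau_2=\bar w\,\partial f_2
$$
do not depend on the choices. (The function $4\varsigma$ is Calabi's diastasis \cite{Calabi} between a point and its image under $\iota$.) We have $\sigma=\partial\eta+\ell\tau_2$ and $\dbar\eta=\ell\tau_1$. Expanding $\partial\dbar|\eta|^2$ gives
\begin{equation}\label{eq:split}
\tfrac i2\sigma\wedge\bar\sigma=\tfrac i2\partial\dbar|\eta|^2+\tfrac{i\ell}2(\partial\eta\wedge\bar\tau_2+\tau_2\wedge\dbar\bar\eta)+(d\zeta)^{1,1}+\ell^2\gamma_0,
\end{equation}
where $\zeta=\frac{i\ell}2(\eta\bar\tau_1-\bar\eta\tau_1)$ and $\gamma_0=\frac i2(\tau_2\wedge\bar\tau_2-\tau_1\wedge\bar\tau_1)$. Extend $\gamma_0$ to a fixed invariant real $(1,1)$-form on $S$ vanishing near $\Gamma_\pm$.

Near $\tilde D$ the letter $u$ will stand for $\varsigma+|\eta|^2$. Choose $c_0>0$ so that the discs of radius $3c_0$ about the $2$-torsion points of $E$ are embedded and disjoint. Our approximate solution is
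\begin{equation}\label{eq:omega0}
\omega_0=\omega_{S,\ell}+\tfrac i2\sigma\wedge\bar\sigma-\ell^2\gamma_0+\tfrac i2\partial\dbar\big(\chi_{c_0\ell}(\Psi_\eps-u)\big)-\big(d(\chi_{c_0\ell}\,\zeta)\big)^{1,1}.
\end{equation}

\begin{lemma}\label{lem:smooth}
The form $\omega_0$ is smooth on $X$, and $dd^c\omega_0=-\ell^2(\phi_\ell\wedge\bar\phi_\ell+dd^c\gamma_0)$ is the pull-back of a smooth form on $B$ with integral $\frac12\ell^2\|\kappa\|^2$.
\end{lemma}

\begin{proof}
By \eqref{eq:split}, where $\chi_{c_0\ell}=1$ we have
$$
\omega_0=\tfrac i2\partial\dbar(G+\Psi_\eps)+\tfrac{i\ell}2(\partial\eta\wedge\bar\tau_2+\tau_2\wedge\dbar\bar\eta).
$$
Now $\Psi_\eps-\frac12\eps^2\log u^2$ is a smooth function of $u^2$. In the chart $(z,w^2,y/w)$ of $X$ we have $u^2=|w^2|^2(Q+|y/w+\ell f_1|^2)^2$, and the other chart is similar. So the first term is smooth. The second is smooth because $w\,dy$ and $w\,dw$ are holomorphic on $X$.

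The formula for $dd^c\omega_0$ follows from \eqref{eq:omega0}. Near $D$ this form equals $-2\ell^2\operatorname{Re}\big(\dbar\partial(wf_1)\wedge\partial\dbar(w\bar f_2)\big)$. This is a real analytic top form which is even in $w$ and in $\bar w$ separately, so it is smooth on $B$. Its integral over $B$ is half its integral over $S$.
\end{proof}

Let $r$ be a positive function on $X$ which is uniformly comparable to $(\eps^2+u)^{1/2}$ on the support of $\chi_{c_0\ell}$ near $\tilde D$, to $(\ell^2+\varsigma)^{1/2}$ at the other points over a neighbourhood of $D$, to $(\rho^2+u)^{1/2}$ over a neighbourhood of $\Gamma$, and to $1$ elsewhere. From now on, $T=O(f)$ for a smooth tensor $T$ means $|\nabla^jT|\leq C_jr^{-j}f$ for all $j$. For a small constant $r_0$, which is fixed in Lemma \ref{lem:max}, set
$$
U_D=\{\varsigma\leq r_0^2\},\qquad U_\Gamma=\{u\leq r_0^2\}\supset\pi^{-1}(\Gamma).
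$$
Let $X^\circ$ be the complement of the two analogous sets of radius $r_0/2$, and let $X'=X^\circ\cup U_D$. We write $\Theta(\omega)=\|\Omega\|_\omega\,\omega^2$.

\begin{lemma}\label{lem:approx}
The form $\omega_0$ is a hermitian metric with the following properties. In \emph{(i)} and \emph{(ii)} the constants do not depend on $r_0$.
\begin{enumerate}[\upshape(i)]
\item Within distance $cr$ of any point of $U_D$, in suitable coordinates,
$$
\omega_0=\tfrac i2dz\wedge d\bar z+\omega'+O(r^2+\ell r).
$$
Here $\omega'$ is the K\"ahler metric on the resolution of $(\CC\times\CC/\ell\Pi)/\pm1$ obtained from the flat metric by adding $\frac i2\partial\dbar(\chi_{c_0\ell}(\Psi_\eps-u))$ at the four singular points.
\item Within distance $cr$ of any point of $U_\Gamma$ there is a local fibre coordinate $y'$ with $\omega_0=\omega_{S,\ell}+\frac i2dy'\wedge d\bar y'+O(\ell/r)$. Moreover $\omega_{S,\ell}=\omega^{EH}_\rho+O(r^2)$.
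\item We have $d\omega_0=O(\ell r^{-2})$ on $U_\Gamma$ and $d\omega_0=O(\ell)$ elsewhere. On all of $X$,
$$
\|\Omega\|_{\omega_0}=1+O(\ell^{20\delta}),\quad\Ric=O(\ell^{20\delta}r^{-2}),\quad d\Theta(\omega_0)=O(\ell^{1+20\delta}r^{-2}).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), use equivariant K\"ahler normal coordinates at the nearest point of $D$, and choose $y$ so that $f_1$ vanishes there. Then $G=|z|^2+O(r^4)$, $Q=1+O(r^2)$, and $f_1,\tau_1,\tau_2$ are $O(r)$. The claim follows from \eqref{eq:split}, \eqref{eq:omega0} and the formulae in the previous proof.

For (ii), note that $f_0+f_\ell$ is locally the sum of a pluriharmonic function, possibly with a logarithmic pole along $\Gamma$, and a smooth function which is $O(1)$. The first summand can be absorbed in $y$. The second assertion of (ii) holds because $\rho^4/R^4=R^2$. On $X^\circ$ we have similarly $\omega_0=\omega_S+\frac i2dy'\wedge d\bar y'+O(\ell)$. In particular $\omega_0$ is positive.

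Locally, $\omega_0$ differs from a K\"ahler metric by $O(\ell r)$ on $U_D$, by $O(\ell)$ on $X^\circ$, and by $O(\ell/r)=O(\ell^{1/4})$ on $U_\Gamma$. This gives the bound on $d\omega_0$. Since $20\delta<1/4$, it also reduces the bound on the Ricci tensor to the bound on $\|\Omega\|$.

Outside the supports of the cut-off functions, $\omega_0+\ell^2\gamma_0$ is balanced with $\|\Omega\|=1$, and the errors caused by $\ell^2\gamma_0$ are negligible. On the support of $\chi_{c_0\ell}$ we have $r\leq C\ell$, and (i) gives $\|\Omega\|=1+O(\ell^2+\eps^4\ell^{-4})=1+O(\ell^{20\delta})$. Hence $d\Theta=O(\ell^{20\delta}r^{-1})$ there. On the support of $\chi_R$ we have $r\leq CR$ and $\|\Omega\|=1+O(R^2)$. The form $\omega_{S,\ell}\wedge\phi_\ell$ vanishes for $u\leq R^2$ and is $O(\rho^2R^{-4})$ for $R^2\leq u\leq4R^2$. Hence $d\Theta=O((R^3+\ell\rho^2R^{-2})r^{-2})=O(\ell^{3/2}r^{-2})$ there.
\end{proof}

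Let $k_0$ be the metric on $TX$ defined by $\omega_0$, and let $k_1$ be the metric
$$
\chi_R\diag(e_\rho,e_\rho^{-1},1)+(1-\chi_R)k_0
$$
on $V$, written in the frame $(n,n^{-1},1)$. We rescale both conformally to have determinant one. They agree away from the support of $\chi_R$. Away from the set $\{u<\rho^2\}\subset U_\Gamma$, both $k_0^{-1}k_1$ and its inverse are $O(1)$. We have
\begin{equation}\label{eq:kj}
F_{k_j}=O(r^{-2}),\qquad\Lambda_{\omega_0}F_{k_j}=O(\ell^{20\delta}r^{-2}).
\end{equation}
For $k_0$ this is proved as for the Ricci tensor. The metric $k_1$ is Hermite-Einstein for $u\leq R^2$ by \eqref{eq:radial}, and its matrix is $1+O(\ell^{1/2})$ for $R^2\leq u\leq4R^2$.

We now choose
\begin{equation}\label{eq:alpha}
\alpha=\frac{\ell^2\|\kappa\|^2}{4\pi^2}.
\end{equation}

\begin{lemma}\label{lem:bianchi}
There are metrics $k_j'$ on $V_j|_{U_\Gamma}$ which coincide for $u\geq4\rho^2$, such that $k_j^{-1}k_j'$ and its inverse are $O(1)$, and there is a real $(1,1)$-form $\gamma=O(\ell^{5/4}|\log\ell|\,r^{-1})$ on $X$, such that
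$$
dd^c(\omega_0+\gamma)=\frac\alpha4\mu,\qquad\mu:=\tr F_{k_0'}^2-\tr F_{k_1'}^2.
$$
Here $\mu$ is extended by zero to $X$.
\end{lemma}

\begin{proof}
Put $\sigma'=dy+\ell m\,\partial(\chi_\rho\log e_\rho)$, and take
$$
k_0'=\chi_\rho\omega_\rho^{EH}+(1-\chi_\rho)\tfrac i2\partial\dbar u+\tfrac i2\sigma'\wedge\bar\sigma',\qquad k_1'=\diag(e_\rho^{\chi_\rho},e_\rho^{-\chi_\rho},1).
$$
Both hermitian holomorphic bundles are pulled back from the base, because $TX=\pi^*(TX/E)$ over $U_\Gamma$. So $\mu$ is the pull-back of a compactly supported $\operatorname{U}(2)$-invariant form on $T^*\PP^1$, and $\mu=O(r^{-4})$. The form $\sigma'$ splits $TX/E$ smoothly as $T(T^*\PP^1)\oplus\CC$, compatibly with the flat structures for $u\geq4\rho^2$. By Gauss-Bonnet, $\int\tr F_{k_0'}^2=8\pi^2(2-\frac12)$. Since $c_1(L)^2=-\frac12$, we have $\int\tr F_{k_1'}^2=8\pi^2\cdot\frac12$. Therefore $\int\mu=8\pi^2$.

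Let $\mu_*$ be the form $\mu$ for $\ell=\ell_*$. Integrating \eqref{eq:radial} gives $\mu-\mu_*=dd^c(v\,\omega^{EH}_\rho)$, where $v=O(r^{-2})$ is radial and has compact support. Next, $g=f_\ell-f_{\ell_*}$ is $O(|\log\ell|)$, the forms $\phi_\ell$ and $\phi_*$ are $O(r^{-2})$, and
$$
\phi_\ell\wedge\bar\phi_\ell-\phi_*\wedge\bar\phi_*=\partial\dbar(\bar g\phi_*-g\bar\phi_\ell).
$$
By Lemma \ref{lem:smooth}, it follows that
$$
\frac\alpha4\mu-dd^c\omega_0=dd^c\gamma_1+\ell^2\pi^*\nu,\qquad\nu=\frac{\|\kappa\|^2}{16\pi^2}\mu_*+\phi_*\wedge\bar\phi_*+dd^c\gamma_0,
$$
where $\gamma_1=O(\ell^2|\log\ell|\,r^{-2})$ is real and supported near $\pi^{-1}(\Gamma)$. The form $\nu$ is smooth on $B$, independent of $\ell$, and has integral zero. So $\nu=dd^c\gamma_2$ for a fixed form $\gamma_2$ on $B$, whose pull-back is $O(r^{-2})$ on $U_\Gamma$ and $O(1)$ elsewhere. Take $\gamma=\gamma_1+\ell^2\pi^*\gamma_2$, and note that $\ell^2/\rho=\ell^{5/4}$.
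\end{proof}

\section{New solutions by gluing}\label{sec:gluing}

By Lemma \ref{lem:approx}, the ball of radius $cr(x)$ about any point $x$ has uniformly bounded geometry, once it is rescaled by $r(x)^{-1}$ and, where $r\gg\ell$, the fibres are unwrapped. Let $\|T\|_{k,\nu}$ be the supremum over $x$ of $r(x)^\nu$ times the scale-invariant $C^{k,1/2}$ norm of $T$ on this ball. It controls $r^{\nu+j}|\nabla^jT|$ for $j\leq k$. The interior Schauder estimates hold in these norms with uniform constants.

We take $L^p$ norms with respect to $\ell^{-2}\omega_0^3$. The set where $r$ is comparable to $t$ has measure comparable to $\min(t^4\ell^{-2},t^2)$ in $U_D$, and to $t^4$ in $U_\Gamma$. In particular $\|r^{-2}\|_{L^1}\leq\ell^{-\delta}$.

Let $\mathcal K$ be the set of pairs $(\varphi,\xi)$, formed by a real $(1,1)$-form and a real one-form, such that
$$
\|\varphi\|_{2,1}\leq\ell^{1+20\delta},\qquad\|\xi\|_{3,0}\leq\ell^{1+18\delta}.
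$$
Throughout this section
\begin{equation}\label{eq:ansatz}
\omega=\omega_0+\varphi+(d\xi)^{1,1},\qquad(\varphi,\xi)\in\mathcal K,
\end{equation}
and all constants are uniform over $\mathcal K$. From $r\geq c\eps$ and the volume bounds we get
\begin{equation}\label{eq:small}
\|\omega-\omega_0\|_{2,0}\leq C\ell^{13\delta},\quad\|d\omega\|_{L^2(U_D)}\leq\ell^{17\delta},\quad\|d\omega\|_{L^2(X\setminus U_D)}\leq\rho.
\end{equation}
We write $P_\omega=i\Lambda_\omega\dbar\partial$, and $\Delta$ for the Hodge Laplacian of $\omega_0$.

\begin{lemma}\label{lem:max}
For $r_0$ small enough the following holds, with $P=P_\omega$ or $P=\Delta$. Let $A\geq0$, and let $v\geq0$ be continuous, of class $C^2$ with $Pv\leq Ar^{-2}$ where $v>0$. Then
$$
\sup_Xv\leq C\big(\|v\|_{L^2(X^\circ)}+\ell^{-\delta}A\big).
$$
If the hypothesis holds only on $X'$, the same bound holds on $X\setminus U_\Gamma$.
\end{lemma}

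\begin{proof}
On the closure of $X\setminus(U_D\cup U_\Gamma)$ this is the local maximum principle \cite[Theorem 9.20]{GT} on the unwrapped balls, applied to smooth convex approximations of $(v-t)^+$ as $t\to0$. By the maximum principle it remains to find $b$ on $U_D\cup U_\Gamma$ with $|b|\leq C\ell^{-\delta}$ and $Pb\geq cr^{-2}$. By Lemma \ref{lem:approx} and \eqref{eq:small}, we may compute with the model metrics at the cost of relative errors $Cr_0^2+o(1)$.

On $U_\Gamma$ take $b=-\log x_\rho$ and use \eqref{eq:radial}. On $U_D$ take $b=b_1+C_1b_2$, where
$$
b_1=-\chi_{c_0\ell}\log(x_\eps/\ell^2),\qquad b_2=(1-\chi_\eps)(1-H),\qquad H=(1+\varsigma/\ell^2)^{\delta/2}.
$$
By \eqref{eq:radial}, $Pb_1\geq cr^{-2}$ where $u\leq c_0^2\ell^2$, and $Pb_1\geq-Cr^{-2}$ elsewhere. We have
$$
|\nabla^2b_2|+r^{-1}|\nabla b_2|\leq CH(\ell^2+\varsigma)^{-1}.
$$
For $r^2\geq\eps\ell$ the model metric is flat up to $o(1)$, and a computation in the $w$-plane gives $Pb_2\geq cH(\ell^2+\varsigma)^{-1}$. For $r^2\leq\eps\ell$ we have $|Pb_2|\leq C\ell^{-2}=o(r^{-2})$. So $b$ has the required properties when $C_1$ is large.
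\end{proof}

The double cover of $X^\circ$ is an $E$-bundle over a fixed connected domain in $S$. There $\sigma$ gives a smooth splitting $TX=p^*TS\oplus\CC$. The Levi-Civita connection of $\omega_0$ and the Chern connection of $k_0$ both differ by $O(\ell)$ from the pull-back connection $\nabla^S$. Separating a tensor $s$ into its average along the fibres and the remainder, we obtain
\begin{equation}\label{eq:bulk}
\|s-s_\parallel\|_{L^2(X^\circ)}\leq C\|\nabla^Ss\|_{L^2(X^\circ)},
\end{equation}
where $s_\parallel$ is the orthogonal projection of $s$ to the $\nabla^S$-parallel tensors.

\begin{lemma}\label{lem:forms}
The operator $\Delta$ is invertible on one-forms, and $\|\beta\|_{3,0}\leq C\ell^{-\delta}\|\Delta\beta\|_{1,2}$.
\end{lemma}

\begin{proof}
Put $A=\sup r^2|\nabla^*\nabla\beta|$ and $M=\sup|\beta|$. Integration by parts gives $\|\nabla\beta\|^2_{L^2}\leq\ell^{-\delta}AM$. The $\nabla^S$-parallel one-forms are spanned by $\sigma$ and $\bar\sigma$, which are odd under $\iota$. Hence $\beta_\parallel=0$, and $\|\beta\|_{L^2(X^\circ)}\leq C(\ell^{-\delta}AM)^{1/2}$ by \eqref{eq:bulk}. Kato's inequality and Lemma \ref{lem:max} now give $M\leq C\ell^{-\delta}A$. By Bochner's formula and Lemma \ref{lem:approx}, $A\leq\|\Delta\beta\|_{1,2}+C\ell^{20\delta}M$. The last term can be absorbed, and the Schauder estimates finish the proof.
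\end{proof}

For endomorphisms, \eqref{eq:bulk} leaves the parallel tensor $q=\diag(1,1,-2)$ uncontrolled. The next lemma shows that the Eguchi-Hanson metrics along $\tilde D$ control it.

\begin{lemma}\label{lem:poincare}
For every $\theta>0$ there is $C_\theta$ such that the following holds for small $\ell$. If $s$ is a trace-free endomorphism of $TX$ over $X'$ with $|\nabla^{k_0}s|\leq f+\ell^\delta r^{-1}|s|$, then
$$
\|s\|_{L^2(X^\circ)}\leq C_\theta\ell^{-5\delta}\|f\|_{L^2(X')}+\theta\sup_{U_D}|s|.
$$
\end{lemma}

\begin{proof}
Put $M=\sup_{U_D}|s|$. Fix a small $r_1$, and enlarge $X^\circ$ to the subset $X^1\subset X'$ obtained by removing $\{\varsigma<r_1^2\}$. By \eqref{eq:bulk} for $X^1$, we have $s=\lambda q+s'$ with $\lambda\in\CC$ and
\begin{equation}\label{eq:sprime}
\|s'\|_{L^2(X^1)}\leq C(r_1)\big(\|f\|_{L^2(X')}+\ell^\delta\|s\|_{L^2(X^1)}\big).
\end{equation}
In the rest of the proof, constants written $C$ do not depend on $r_1$.

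Fix one chart $(z,w)$ along $D$. Let $N=\ker dz\subset TX$, and let $s_N$ be the trace-free part of the compression of $s$ to $N$. By Lemma \ref{lem:approx}(i) the second fundamental form of $N$ is bounded. Hence
$$
|\nabla s_N|\leq C\big(f+(1+\ell^\delta r^{-1})M\big).
$$
In each slice $z=\mathrm{const}$ choose a chain of connected regions $\mathcal A_0,\dots,\mathcal A_J$, with $r$ comparable to $t_j=2^j\eps$ on $\mathcal A_j$, as follows. The first is the neighbourhood $u\leq4\eps^2$ of one exceptional curve. It is followed by dyadic annuli about that curve up to radius $c_0\ell$, then by $\{|w|\leq4\ell\}$ with the four sets $u\leq c_0^2\ell^2/16$ removed, and then by the preimages of dyadic annuli in $w$. The last region lies in $X^1$, with $t_J$ comparable to $r_1$. Consecutive regions overlap in a definite proportion, and each satisfies the scalar $L^1$ Poincar\'e inequality at scale $t_j$.

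On $\mathcal A_0$ the rescaled connection on $N$ converges to the Levi-Civita connection of the Eguchi-Hanson metric, which has no parallel trace-free endomorphism. So $\avg_{\mathcal A_0}|s_N|\leq C\eps\avg_{\mathcal A_0}|\nabla s_N|$. Applying the scalar inequality to $|s_N|$ along the chain, we get
$$
\avg_{\mathcal A_J}|s_N|\leq C\sum_jt_j\avg_{\mathcal A_j}|\nabla s_N|.
$$
Integrate in $z$. By Cauchy-Schwarz and the volume bounds, the right hand side becomes at most
$$
C\sum_j\Big(\max(\ell/t_j,1)\|f\|_{L^2(X')}+(t_j+\ell^\delta)M\Big)\leq C\ell^{-5\delta}\|f\|_{L^2(X')}+Cr_1M.
$$
The eigenvalues of $q$ on $N$ are $1$ and $-2$, so $|q_N|\geq c$. Therefore
$$
|\lambda|\leq C\ell^{-5\delta}\|f\|_{L^2(X')}+Cr_1M+C(r_1)\|s'\|_{L^2(X^1)}.
$$
Finally $\|s\|_{L^2(X^1)}\leq C|\lambda|+\|s'\|_{L^2(X^1)}$. Choose $r_1$ small in terms of $\theta$, and absorb the last term of \eqref{eq:sprime}.
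\end{proof}

Write $K_h=i\Lambda_\omega F_h$. We will use a standard identity (cf.\ \cite{LT,Simpson}). Let $h=ke^s$, and let $s_a$ be the eigenvalues of $s$. Applying $i\Lambda_\omega\dbar$ to $\tr(s\,e^{-s}\partial_ke^s)=\frac12\partial|s|^2$ gives, in a unitary eigenframe,
$$
\tfrac12P_\omega|s|^2+\sum_{a,b}\frac{e^{s_b-s_a}-1}{s_b-s_a}\,|(\partial_ks)_{ab}|^2=\tr\big(s(K_h-K_k)\big).
$$
The terms with $a=b$ add up to at least $|\partial|s||^2$. So if $s$ is uniformly bounded and $|K_h|_h+|K_k|_k\leq Ar^{-2}$, then
\begin{equation}\label{eq:sub}
P_\omega|s|\leq Ar^{-2}\ \text{ where }s\neq0,\qquad P_\omega|s|^2+c|\nabla^ks|^2\leq2Ar^{-2}|s|.
\end{equation}
The linearized identity shows that \eqref{eq:sub} also holds for every $k$-hermitian $s$ with $|i\Lambda_\omega\dbar\partial_ks|\leq Ar^{-2}$.

\begin{lemma}\label{lem:HE}
For $j=0,1$ there is a unique metric $h_j=k_je^{s_j}$ on $V_j$ with
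$$
K_{h_j}=0,\qquad\tr s_j=0,\qquad\|s_j\|_{4,0}\leq\ell^{3\delta/2}.
$$
Its Chern connection is irreducible.
\end{lemma}

\begin{proof}
Call $k=k_je^{s'}$ \emph{close} if $\tr s'=0$ and $\|s'\|_{4,0}\leq\ell^{3\delta/2}$. We claim that if $k$ is close and $s$ is trace-free and satisfies \eqref{eq:sub} on $X$, then
\begin{equation}\label{eq:key}
M:=\sup|s|\leq C\ell^{-11\delta}A.
\end{equation}
Multiply the second inequality in \eqref{eq:sub} by $\omega^3$ and integrate by parts once. This gives $\|\nabla^ks\|_{L^2}^2\leq C\ell^{-\delta}AM+CM\|d\omega\|_{L^2}\|\nabla^ks\|_{L^2}$, and by \eqref{eq:small}
$$
\|\nabla^ks\|_{L^2}\leq C(\ell^{-\delta}AM)^{1/2}+C\ell^{17\delta}M.
$$
Over $X'$ we have $(V_j,k_j)=(TX,k_0)$, so Lemma \ref{lem:poincare} applies with $f=C|\nabla^ks|$. Together with Lemma \ref{lem:max} it yields
$$
M\leq C\ell^{-\delta}A+CC_\theta\big((\ell^{-11\delta}AM)^{1/2}+\ell^{12\delta}M\big)+C\theta M.
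$$
Taking $\theta$ small proves \eqref{eq:key}.

By \eqref{eq:kj} and \eqref{eq:small}, $\|K_{k_j}\|_{2,2}\leq C\ell^{13\delta}$. For $t\in[0,1]$ consider the equation
$$
e^{s/2}K_he^{-s/2}=(1-t)K_{k_j}
$$
for a close metric $h=k_je^s$. Both sides are trace-free and $k_j$-hermitian, and $s=0$ solves it at $t=0$. For any solution, \eqref{eq:key} gives $\sup|s|\leq C\ell^{2\delta}$. The Schauder estimates then give
$$
\|s\|_{4,0}\leq C\big(\ell^{2\delta}+\ell^{13\delta}+\|s\|_{4,0}^2\big)\leq C\ell^{2\delta}<\ell^{3\delta/2}.
$$
The linearization at a solution is elliptic of index zero. An element $h^{-1}\dot h$ of its kernel satisfies $|i\Lambda_\omega\dbar\partial_h(h^{-1}\dot h)|\leq C\ell^{13\delta}r^{-2}|h^{-1}\dot h|$, so it vanishes by \eqref{eq:key}. Hence the set of $t$ for which there is a solution is open and closed, and it contains $1$. Uniqueness and irreducibility follow from \eqref{eq:key} with $A=0$.
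\end{proof}

The bound on $s_j$ is too weak to control the Bianchi identity near $\tilde D$, where $\alpha r^{-2}$ is as large as $\ell^{-10\delta}$. The difference of the two metrics is, however, much smaller than this bound.

\begin{lemma}\label{lem:cancel}
On $U_D$ we have $\|h_0^{-1}h_1-1\|_{4,0}\leq C\ell^{-5\delta}\rho$.
\end{lemma}

\begin{proof}
Let $\vartheta$ be the function $1-\chi_\rho$ on $U_\Gamma$, extended by $1$. Then $\|d\vartheta\|_{L^2}\leq C\rho$. On the support of $\vartheta$ the metrics $h_0$ and $h_1$ live on the same holomorphic bundle. There $s=\log(h_0^{-1}h_1)$ is trace-free and uniformly bounded, and it satisfies \eqref{eq:sub} with $A=0$. Put $M=\sup_{X\setminus U_\Gamma}|s|$. Multiplying by $\vartheta^2\omega^3$, integrating by parts and using \eqref{eq:small}, we find
$$
\|\vartheta\nabla^{h_0}s\|_{L^2}\leq C\big\||s|(|d\vartheta|+\vartheta|d\omega|)\big\|_{L^2}\leq C(\rho+\ell^{17\delta}M).
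$$
Lemmas \ref{lem:max} and \ref{lem:poincare} give $M\leq CC_\theta(\ell^{-5\delta}\rho+\ell^{12\delta}M)+C\theta M$, so $M\leq C\ell^{-5\delta}\rho$. The endomorphism $H=h_0^{-1}h_1$ solves $\Lambda_\omega\dbar(H^{-1}\partial_{h_0}H)=0$. By Lemma \ref{lem:HE} we may read this as a linear elliptic equation for $H-1$ with uniformly bounded coefficients, and the Schauder estimates apply.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\iota$ be a non-symplectic involution of a K3 surface $S$, with fixed points, such that $S/\iota$ contains a smooth rational curve of square $-2$. Let $E$ be an elliptic curve, let $\kappa$ be any class as in \eqref{eq:kappa}, and let $Z\to S$ be the corresponding principal $E$-bundle. Let $X$ be the crepant resolution of $Z/\iota$, and let $V$ be the rank three bundle \eqref{eq:V}.

Then for every $\alpha>0$ there are smooth hermitian metrics $\omega$ on $X$, $h$ on $V$ and $h_0$ on the holomorphic tangent bundle which solve \eqref{eq:HS} and \eqref{eq:HYM}, with $\nabla$ the Chern connection of $h_0$. Both $V$ and $TX$ are stable with respect to the balanced class of the solution.
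\end{theorem}

\begin{proof}
Multiplying $\omega$ and $\alpha$ by the same constant preserves the equations. So we may take $\alpha$ as in \eqref{eq:alpha}, with $\ell$ small. We construct a map $(\varphi,\xi)\mapsto(\varphi',\xi')$ from $\mathcal K$ to itself whose fixed points are solutions. Let $\omega$ be given by \eqref{eq:ansatz}, and let $h_0,h_1$ be given by Lemma \ref{lem:HE}.

\emph{The Bianchi identity.} For metrics $h=ke^s$ consider the Bott-Chern form \cite{Don}
$$
\mathcal B(h,k)=\int_0^1\tr(s\,iF_{ke^{ts}})\,dt,\qquad dd^c\mathcal B(h,k)=\tr F_h^2-\tr F_k^2.
$$
Let $k_j''$ be the metric on $V_j$ equal to $\chi_{4\rho}k_j'+(1-\chi_{4\rho})h_0$ on $U_\Gamma$ and to $h_0$ elsewhere. Then $\tr F_{k_0''}^2-\tr F_{k_1''}^2=\mu$. Define
$$
\varphi'=\gamma+\frac\alpha4\big(\mathcal B(h_0,k_0'')-\mathcal B(h_1,k_1'')\big).
$$
By Lemma \ref{lem:bianchi},
\begin{equation}\label{eq:BI}
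dd^c(\omega_0+\varphi')=\frac\alpha4(\tr F_{h_0}^2-\tr F_{h_1}^2).
\end{equation}
Outside $U_D$ the two Bott-Chern forms are bounded in the norm $\|\cdot\|_{2,2}$, and $\alpha/r\leq C\ell^{5/4}$. On $U_D$ the first one vanishes. The second is $\mathcal B(h_1,h_0)$, whose norm there is at most $C\ell^{3/4-5\delta}$ by Lemma \ref{lem:cancel}, while $\alpha/r\leq C\ell^{1-5\delta}$. Therefore
$$
\|\varphi'\|_{2,1}\leq C\big(\ell^{5/4}|\log\ell|+\ell^{7/4-10\delta}\big)\leq\ell^{1+20\delta}.
$$

\emph{The conformally balanced equation.} The derivative of $\Theta$ at $\omega_0$ in a direction $\beta$ of type $(1,1)$ is $\|\Omega\|_{\omega_0}\big(2\omega_0\wedge\beta-\frac12(\Lambda_{\omega_0}\beta)\omega_0^2\big)$. For every real two-form $\beta$ there is the pointwise identity
$$
2\omega_0\wedge\beta^{1,1}-\tfrac12(\Lambda_{\omega_0}\beta)\,\omega_0^2=\omega_0\wedge\beta-*\beta,
$$
which is checked on $\omega_0$, on primitive $(1,1)$-forms and on forms of type $(2,0)+(0,2)$. By Lemma \ref{lem:approx} and \eqref{eq:small} it follows that
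\begin{gather*}
\Theta(\omega)=\Theta(\omega_0)+\omega_0\wedge d\xi-*d\xi+\mathcal N,\\
\|\mathcal N\|_{2,1}\leq C\big(\|\varphi\|_{2,1}+\ell^{13\delta}\|\xi\|_{3,0}\big).
\end{gather*}
Define $\xi'$ by
\begin{equation}\label{eq:xi}
\Delta\xi'=d^*d\xi-*d\Theta(\omega)=-*\big(d\Theta(\omega_0)+d\omega_0\wedge d\xi+d\mathcal N\big).
\end{equation}
Since $d\omega_0=O(\ell^{1/4}r^{-1})$, the norm $\|\cdot\|_{1,2}$ of the right hand side is at most $C\ell^{1+20\delta}$. By Lemma \ref{lem:forms}, $\|\xi'\|_{3,0}\leq C\ell^{1+19\delta}\leq\ell^{1+18\delta}$. The right hand side of \eqref{eq:xi} is coclosed, so $d^*\xi'=0$.

\emph{The fixed point.} The set $\mathcal K$ is convex, and compact in $C^2\times C^3$. Our map is continuous in this topology, by the Arzel\`a-Ascoli theorem and the uniqueness in Lemmas \ref{lem:forms} and \ref{lem:HE}. Schauder's theorem gives a fixed point. There \eqref{eq:xi} reads $d\Theta(\omega)=0$, and \eqref{eq:BI} is the Bianchi identity with $h=h_1$, because $dd^c(d\xi)^{1,1}=0$.

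\emph{Regularity and stability.} In holomorphic coordinates the equation $d\Theta(\omega)=0$ says that $g^{j\bar k}\partial_jg_{a\bar k}=\frac12g^{j\bar k}\partial_ag_{j\bar k}$. Differentiating it, we see that the coefficients of $\Lambda_\omega i\partial\dbar\omega$ equal $g^{j\bar k}\partial_j\partial_{\bar k}g_{a\bar b}$ up to terms quadratic in the first derivatives of $g$ (cf.\ \cite{PPZ}). Suppose $\omega\in C^{k,1/2}$ with $k\geq2$. Then $h_j\in C^{k+2,1/2}$, so $dd^c\omega\in C^{k,1/2}$, and therefore $\omega\in C^{k+1,1/2}$. Thus the solution is smooth. Finally, a bundle with an irreducible Hermite-Einstein connection is stable \cite{LT}.
\end{proof}

\begin{remark}
As in \cite{GF}, a complex gauge transformation makes $\nabla$ unitary for $\omega$ without affecting the equations. The relation \eqref{eq:alpha} is the integrated Bianchi identity on the torus bundle $Z$ for a gauge bundle on $S$ with $c_2=22$, one instanton having been removed at each of $\Gamma_\pm$.
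\end{remark}

\section{Examples of chiral solutions}\label{sec:examples}

We now compare the threefolds and the solutions of Theorem \ref{thm:main} with the torus bundles from which they are built.

\begin{theorem}\label{thm:top}
In the situation of Theorem \ref{thm:main}:
\begin{enumerate}[\upshape(i)]
\item $X$ is simply connected, and $\chi(X)=\int_Xc_3(V)=-12K_B^2$.
\item $X$ is not bimeromorphic to a K\"ahler manifold.
\item If $\kappa$ is divisible by an odd integer $n>1$ in $\Pic(S)\otimes\Pi$, then $H^4(X,\ZZ)$ has an element of order $n$.
\item For small $\ell$, the Bismut connection of $\omega$ has holonomy $\operatorname{SU}(3)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) The map $\pi_1(Z)\to\pi_1(Z/\iota)$ is onto because $\iota$ has a fixed point. The group $\pi_1(Z)$ is generated by loops in a fibre over $D$, and the image of this fibre is a sphere. So $Z/\iota$ is simply connected, and resolving a curve of $A_1$ singularities does not change the fundamental group. Since $\chi(Z)=0$, we have $\chi(X)=\frac32\chi(\tilde D)=6\chi(D)$, and $\chi(D)=-2K_B^2$ by adjunction. The third Chern forms of $k_0''$ and $k_1''$ agree outside the set $\{u\leq4\rho^2\}\subset U_\Gamma$. On that set they vanish, being pulled back from a surface. Hence $c_3(V)=c_3(X)$.

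(ii) By Lemma \ref{lem:smooth}, the pull-back to $X$ of a volume form on $B$ is exact. On a K\"ahler modification of $X$ it would pair positively with the K\"ahler form.

(iii) By the Leray spectral sequence, the image of $H^4(S,\ZZ)$ in $H^4(Z,\ZZ)$ is the cokernel of the map $H^2(S,\ZZ)\otimes\Pi^*\to H^4(S,\ZZ)$ given by $\kappa$. This is a finite cyclic group of order divisible by $n$. It is fixed by $\iota$, and it injects into the cohomology of the blow-up. With coefficients in $\ZZ[\frac12]$, the invariant cohomology of the blow-up is the cohomology of $X$.

(iv) The holonomy group is connected, and it lies in $\operatorname{SU}(3)$ by the second equation in \eqref{eq:HS} \cite{Strom}. On $X'$ the Bismut connection differs from $\nabla^{k_0}$ by at most $C\ell^{13\delta}r^{-1}$. A parallel trace-free endomorphism has constant norm, so it vanishes by Lemma \ref{lem:poincare} with $f=0$. The holonomy therefore acts irreducibly on $\CC^3$, and it is either $\operatorname{SU}(3)$ or a conjugate of $\operatorname{SO}(3)$.

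Suppose that the second case occurs along a sequence $\ell\to0$. Over $X^\circ$ the Bismut curvature converges to the curvature of $\omega_S$. At a non-flat point the latter is a non-zero trace-free symmetric operator on $\mathfrak{su}(2)$. Its image has dimension at least two, so it generates $\mathfrak{su}(2)$. In the limit, a conjugate of $\mathfrak{so}(3)$ would equal the reducible subalgebra $\mathfrak{su}(2)$, which is impossible.
\end{proof}

\begin{corollary}\label{cor:ex}
Let $\alpha>0$, and let $d$ be an integer with $|d|\leq8$. There are infinitely many homotopy types of compact simply connected threefolds with Euler characteristic $-12d$, not bimeromorphic to K\"ahler manifolds, which carry solutions of \eqref{eq:HS} and \eqref{eq:HYM} with Bismut holonomy $\operatorname{SU}(3)$, a stable gauge bundle, and $6|d|$ generations.
\end{corollary}

\begin{proof}
We first find a rational surface $B$ with $K_B^2=d$, a smooth curve in $|-2K_B|$, and a curve $\Gamma$ as in \eqref{eq:hyp}. For $d>0$, blow up the Hirzebruch surface $\mathbb F_2$ at $8-d$ general points. Then $|-2K_B|$ has no base points, and $\Gamma$ is the negative section.

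For $d\leq0$, take a rational elliptic surface with a fibre $F$ of type $I_{|d|}$ and another fibre of type $I_2$ \cite{Persson}, and blow up the nodes of $F$. The strict transform of $F$ together with a further smooth fibre is a smooth curve in $|-2K_B|$. For $\Gamma$ take a component of the $I_2$ fibre.

In both cases the double cover $S$ is a K3 surface. Apply Theorems \ref{thm:main} and \ref{thm:top} to $\kappa=n\lambda([\Gamma_+]-[\Gamma_-])$, with $0\neq\lambda\in\Pi$ and $n$ odd. The torsion of $H^4(X,\ZZ)$ is unbounded as $n$ grows.
\end{proof}

\begin{remark}
The cancellation in Lemma \ref{lem:cancel} uses that $\nabla$ and the gauge connection solve the same equation. Our proof therefore does not apply when $\nabla$ is the Chern connection of $\omega$. Along the exceptional divisors our solutions have curvature larger than $1/\alpha$, so they are exact solutions of \eqref{eq:HS} but lie outside the range of perturbation theory in $\alpha$. As in \cite{GF}, we have not imposed flux quantization.
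\end{remark}

The T-duality of \cite{GF} replaces $\kappa$ by a rational multiple and preserves $\alpha$, so it keeps us within the hypotheses of Theorem \ref{thm:main}. A T-dual pair of torus bundles thus gives two simply connected solutions with the same number of generations. By Theorem \ref{thm:top}(iii), the change of fundamental group found in \cite{GF} can reappear as a change of torsion in cohomology. Whether these resolved pairs are $(0,2)$-mirrors remains open. So does the problem of Becker, Tseng and Yau without the hypothesis \eqref{eq:hyp}, and for groups of order three, four and six.

\end{document}
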